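\documentclass[a4paper,oneside]{article}
\usepackage[top=4cm,bottom=3.5cm,left=3.5cm,right=3.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[UKenglish]{babel}
\usepackage{amsthm,amsmath,amssymb,mathtools}
\usepackage{hyperref}

\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\hK}{\widehat K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\DeclarePairedDelimiter{\set}{\{}{\}}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\ip}{\langle}{\rangle}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
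\newtheorem{lemma}[thm]{Lemma}
\newtheorem{pr}[thm]{Proposition}
\newtheorem{co}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{problem}[thm]{Problem}
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\newtheorem*{pwsp}{Pairwise Sum-Product Theorem}
\numberwithin{equation}{section}

\title{Ramsey's Witnesses for Sums and Products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Hindman's pattern $x,y,x+y,xy$ has an infinite version over $\Q$, and over every infinite field. For every finite colouring there is an infinite sequence $(h_i)$ such that all the elements $h_i$, $h_j/h_i$ and $h_i+h_j/h_i$, for $i<j$, have the same colour. In the language of Di Nasso, Luperi Baglini, Mamino, Mennuni and Ragosta, the pattern is \emph{Ramsey partition regular} in the pair $(x,xy)$. This strengthens the Bowen--Sabok Theorem from one quadruple to a quadruple for every pair of terms of an infinite sequence. The proof determines a characteristic factor for the pattern in actions of the affine group.
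\end{abstract}

\tableofcontents

\section{Introduction}

A configuration is \emph{partition regular} (PR) over a set if every finite colouring of that set contains a monochromatic copy of it. By Schur's Theorem, $x,y,x+y$ is PR over $\N$, and hence so is $x,y,xy$. N.~Hindman showed that each of these statements has an infinite version, in which all finite sums, or all finite products, of an infinite sequence share a colour~\cite{Hin74}. He also asked whether the combined pattern
\begin{equation}\label{eq:pattern}
x,\qquad y,\qquad x+y,\qquad xy
\end{equation}
is PR~\cite{Hin79}.

The finite problem has seen much progress. B.~Green and T.~Sanders solved it in large prime fields~\cite{GS}, and J.~Moreira proved that $x,x+y,xy$ is PR over $\N$~\cite{Mor}. M.~Bowen and M.~Sabok proved that~\eqref{eq:pattern} is PR over $\Q$~\cite{BS}, and R.~Alweiss extended this to the sums and products of any finite number of terms~\cite{Alw}. A proof of the corresponding statement over $\N$ was announced in September 2026~\cite{OAI}.

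The infinite problem looks different, because its most obvious formulation is false~\cite{Hin84}.

\begin{pwsp}
Some finite colouring of $\N$ admits no infinite set all of whose pairwise sums and pairwise products have the same colour.
\end{pwsp}

There is, however, more than one way to ask for an infinite version of a pattern. M.~Di Nasso, L.~Luperi Baglini, M.~Mamino, R.~Mennuni and M.~Ragosta~\cite{RW} call a formula \emph{Ramsey partition regular} (Ramsey PR) in a chosen pair of its variables if, in every finite colouring, some infinite sequence $(h_i)$ has the following property: all pairs $(h_i,h_j)$ with $i<j$, substituted for the chosen variables, extend to solutions in one fixed colour. The definition makes sense over any infinite set, with injective sequences in place of increasing ones. For the formula
\[
\phi(x,y,z,t)\coloneqq(x\ne y)\wedge(x+y=z)\wedge(xy=t),
\]
the theorem above rules out the pair $(x,y)$ over $\N$. The pair $(x,t)$ is left open in~\cite[Table~3 and Problem~6.4]{RW}, where it is pointed out that a positive answer would be stronger than the partition regularity of~\eqref{eq:pattern}. That question is posed over $\N$. We answer it, in the positive, over every infinite field.

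\begin{alphthm}\label{thm:A}
For every finite colouring of an infinite field $K$ there is a sequence $(h_i)_{i\in\N}$ of distinct nonzero elements of $K$ such that the set
\[
\set*{h_i\mid i\in\N}\cup\set*{\frac{h_j}{h_i}\Bigm| i<j}\cup\set*{h_i+\frac{h_j}{h_i}\Bigm| i<j}
\]
is monochromatic. If $K=\Q$, the sequence may be taken positive and increasing.
\end{alphthm}

Each pair $i<j$ gives a copy of~\eqref{eq:pattern}, with $x=h_i$ and $y=h_j/h_i$. Equivalently, there is a sequence $(x_n)$ for which a single colour contains all
\[
x_ix_{i+1}\cdots x_j\quad(i\le j)\qquad\text{and}\qquad x_1\cdots x_i+x_{i+1}\cdots x_j\quad(i<j).
\]
The first two terms $h_1,h_2$ already give the Bowen--Sabok Theorem. Our proof does not use that theorem, nor any other result on the finite problem.

Theorem~\ref{thm:A} follows by iterating the next statement, which also shows that such sequences are plentiful. By a \emph{mean} on $K$ we understand a finitely additive probability measure defined on all subsets of $K$.

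\begin{alphthm}\label{thm:B}
Let a countably infinite field $K$ be finitely coloured. There are a colour $C$ and a mean $m$ on $K$, bounded by a multiple of a translation-invariant mean, such that $m(C)=1$ and every $V\subseteq K$ with $m(V)>0$ contains some $x\ne0$ satisfying
\[
m\bigl(\set{q\in V\mid q/x\in C\text{ and }x+q/x\in C}\bigr)>0 .
\]
\end{alphthm}

To our knowledge, Theorem~\ref{thm:A} is the first result that places a monochromatic copy of the whole of~\eqref{eq:pattern} on every pair from an infinite sequence. The closest infinite results are the following. H.~Zhang and Y.~Zhuge recently proved that every finite colouring of $\N$ admits infinite sets $A,B$ with $(A+B)\cup AB$ monochromatic~\cite{ZZ}. There the elements of $A$ and $B$ need not have that colour, so their theorem does not yield~\eqref{eq:pattern}. The pattern $x,y,x+y,y/x$ has an infinite version over $\N$~\cite{SQ}. Finally, E.~Ackelsberg proved that $x^2+y=z$ is Ramsey PR over $\Q$~\cite{Ack}, although it is not so over $\N$~\cite[Theorem~B]{RW}. In view of this last example, Theorem~\ref{thm:A} should not be read as evidence for the same statement over $\N$, which we do not settle.

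Let us describe the proof and its sources. Following V.~Bergelson and J.~Moreira~\cite{BM}, we work with a measure-preserving action of the affine group of $K$. We study averages of $u(x)v(y)w(xy)f(x+y)$. The identity $(x+y)^2=x^2+2xy+y^2$ shows that quadratic phases contribute to these averages, and so do multiplicative characters. These are the obstructions found in prime fields by Green and Sanders~\cite{GS}. Quadratic phases whose frequency varies from point to point also occur in~\cite{ZZ}, where they are obtained from Host--Kra theory. We show by a direct argument that a varying frequency contributes only if, up to a constant, it commutes with dilations (Theorem~\ref{thm:char}).

The second step produces a set $U_0$ of positive measure such that \emph{every} $U\subseteq U_0$ of positive measure contains $x$ and $xy$, for many $x,y$ with $y$ and $x+y$ in the right colour. Deducing an infinite configuration from a hereditary property of this kind is familiar from the work of B.~Kra, J.~Moreira, F.~K.~Richter and D.~Robertson~\cite{KMRR}. The difficulty is that, as $U$ shrinks, $y$ is confined to smaller and smaller multiplicative Bohr sets, on which the colouring may have new frequencies. We show that, up to a small error, only finitely many frequencies persist as these Bohr sets shrink, and we choose $U_0$ in terms of those.

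Section~\ref{sec:systems} sets up the affine systems we need. Section~\ref{sec:char} determines the characteristic factor, and Section~\ref{sec:pos} constructs $U_0$. In Section~\ref{sec:RPR} we deduce Theorems~\ref{thm:A} and~\ref{thm:B} and restate the former in terms of Ramsey's witnesses. Section~\ref{sec:open} lists some open problems.

\section{Affine systems}\label{sec:systems}

Until Section~\ref{sec:RPR}, $K$ is a countably infinite field of arbitrary characteristic. We assume only basic measure theory and the spectral theorem for countable abelian groups.

\begin{notation}
Let $\T$ be the unit circle. We write the compact dual $\hK$ of $(K,+)$ additively. It is a $K$-vector space via $(\lambda\theta)(t)=\theta(\lambda t)$. We put $e(\theta)\coloneqq\theta(1)$, so the character $\theta$ is the map $t\mapsto e(t\theta)$. The letter $\chi$ always denotes a character of $K^\times$, with $\chi(0)\coloneqq1$.
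\end{notation}

\begin{defin}
A \emph{quadratic phase} is a map $Q\colon K\to\T$ for which there is $\partial Q\in\hK$ with
\[
Q(x+t)=Q(x)Q(t)e(xt\,\partial Q)\qquad(x,t\in K).
\]
Quadratic phases form a group $\cQ$ under multiplication, and $\partial$ is a homomorphism.
\end{defin}

Outside characteristic $2$, these are the maps $x\mapsto e(x\theta_1+x^2\theta_2)$.

\begin{fact}\label{fact:quad}
Every $\theta\in\hK$ equals $\partial Q$ for some $Q\in\cQ$. If $Q\ne1$, the averages of $Q$ along a F\o lner sequence of $(K,+)$ tend to $0$.
\end{fact}
\begin{proof}
The symmetric cocycle $e(xt\theta)$ defines an abelian extension of $K$ by the divisible group $\T$, and this extension splits. For the second claim, either $Q$ is a nontrivial character, or each $x\mapsto Q(x+t)\overline{Q(x)}$ with $t\neq0$ is a constant multiple of one. In the latter case, apply van der Corput's inequality.
\end{proof}

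\begin{defin}
An \emph{affine system} is a probability space $(X,\mu)$ with a measure-preserving action $y\mapsto\lambda y+t$ of the affine group of $K$, and an equivariant measurable map to $\beta K$, the latter carrying its Baire $\sigma$-algebra. We put
\[
A_tf(y)\coloneqq f(y+t),\qquad T_\lambda f(y)\coloneqq f(\lambda y).
\]
We denote by $\Omega$ the $\sigma$-algebra of translation-invariant sets and by $\cI$ that of dilation-invariant sets. Sets and functions on $X$ are considered up to null sets.
\end{defin}

A map from $K$ to a compact metric space extends continuously to $\beta K$. Thus it defines a map on $X$, for which we keep the same name. In this way we regard $Q(y)$, $\chi(y)$ and $y\theta$ as functions on $X$, and subsets of $K$ as subsets of $X$. The defining identity of $Q$ remains valid for $x\in X$ and $t\in K$.

For bounded $I\colon K\to\mathbb C$ and $u\in L^\infty(X)$ we write
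\[
\E_x\,I(x)\coloneqq\int I\dd\mu,\qquad \E_x\,u(x)I(x)\coloneqq\int uI\dd\mu .
\]
The first expression is a mean on $K$, invariant under all maps $x\mapsto\lambda x+t$. Finite sets have mean zero, so we may ignore $x=0$ and regard $\E$ also as an invariant mean on $K^\times$. Means of bounded Hilbert space valued functions are taken weakly. Iterated means are evaluated in the order in which they are written.

The mean ergodic theorem and Wiener's lemma hold for any invariant mean, in the following form.

\begin{fact}\label{fact:wiener}
Let $(V_x)$ be a unitary representation of $(K,+)$ or of $K^\times$, and let $P_\gamma$ be the projection on the eigenspace of the character $\gamma$. Then $\E_xV_xf$ is the projection of $f$ on the invariant vectors, and
\[
\E_x\abs{\ip{V_xf,g}}^2=\sum_\gamma\abs{\ip{P_\gamma f,g}}^2 .
\]
In particular, $\E_x\abs{\int v\,e(x\theta)\dd\mu}^2=\sum_{c\in\hK}\abs{\int_{\set{\theta=c}}v\dd\mu}^2$ for measurable $\theta\colon X\to\hK$ and bounded $v$.
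\end{fact}

Let $\cK$ be the $\sigma$-algebra generated by $\cI$ and all the $\chi$. The $\chi$-eigenspace of $(T_\lambda)$ is $\chi\cdot L^2(\cI)$, and these spaces span $L^2(\cK)$. Hence, by Fact~\ref{fact:wiener}, for $u\in L^\infty(X)$ and $g\in L^2(X)$ we have
\begin{equation}\label{eq:kron}
\E_x\,u(x)T_xg=\sum_\chi\Bigl(\int u\chi\dd\mu\Bigr)\,E(g\overline\chi\mid\cI)\,\chi .
\end{equation}

\begin{defin}
A \emph{homogeneous frequency} is a measurable map $a\colon X\to\hK$ such that $a(\lambda y+t)=\lambda a(y)$ for all $\lambda\in K^\times$ and $t\in K$. Homogeneous frequencies form a $K$-vector space $\cA$.
\end{defin}

It is convenient to enlarge the system until multivalued homogeneous frequencies split into single-valued ones. The idea of saturating a system by repeated extensions is taken from T.~Austin~\cite{Aus}.

\begin{pr}\label{pr:split}
There is an ergodic affine system $X$ with the following property. If $Z$ is a measurable map from $X$ to the finite subsets of $\hK$ and $Z(\lambda y+t)=\lambda Z(y)$ for all $\lambda,t$, then $Z=\set{a_1,\ldots,a_k}$ for some $a_1,\ldots,a_k\in\cA$.
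\end{pr}
\begin{proof}
We use spaces $\beta K\times\hK^J$ with Baire probability measures, where $\lambda y+t$ acts on $\hK^J$ as multiplication by $\lambda$. The affine group is amenable, so there is an ergodic invariant measure when $J=\emptyset$.

Given an ergodic system of this form and a map $Z$ as in the statement, $\abs{Z(y)}$ is a constant $k$. Add $k$ coordinates, listing $Z(y)$ in uniformly random order. An invariant set of the new system occupies a constant proportion of each fibre, and this proportion is a multiple of $1/k!$. Conditioning on a minimal invariant set of positive measure therefore gives an ergodic extension, in which the new coordinates split $Z$.

An inverse limit of ergodic systems is ergodic, since an invariant function has constant conditional expectation on every stage. By transfinite recursion, each of our systems thus has an ergodic extension splitting all of its maps $Z$. Repeat this $\omega_1$ times and take the inverse limit. A measurable $Z$ on the limit depends on countably many coordinates, so it is defined at some stage and split at the next.
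\end{proof}

From now on $X$ is such a system.

\begin{rem}\label{rem:atomless}
A nonzero $a\in\cA$ takes each value with probability $0$. Indeed, $\set{a=0}$ is invariant, hence null, and for $c\ne0$ the infinitely many disjoint sets $\set{a=\lambda c}$ have equal measure.
\end{rem}

\begin{lemma}\label{lem:recurrent}
Let $d\colon X\to\hK$ be $\Omega$-measurable and let $S\subseteq X$ be measurable. If
\[
\E_\rho\,\mu\bigl(\set{y\in S\mid d(\rho y)=\rho d(y)}\bigr)>0,
\]
then $d$ agrees with some $a\in\cA$ on a subset of $S$ of positive measure.
\end{lemma}
\begin{proof}
For $t\in K$ take the mean in $\rho$ of the functions $y\mapsto e(t\,d(\rho y)/\rho)$. At almost every $y$, the result is a positive definite function of $t$ with value $1$ at $0$. So it is the Fourier transform of a probability measure $\kappa_y$ on $\hK$. The map $y\mapsto\kappa_y$ is $\Omega$-measurable. By invariance of the mean, $\kappa_{\lambda y}$ is the image of $\kappa_y$ under multiplication by $\lambda$.

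For finite nonempty $L\subseteq K$, put $F_L(\theta)\coloneqq\abs[\big]{\abs L^{-1}\sum_{t\in L}e(t\theta)}^2$. Expanding the square gives
\[
\int_S\int F_L(\theta-d(y))\dd\kappa_y(\theta)\dd\mu(y)=\E_\rho\int_SF_L\bigl(d(\rho y)/\rho-d(y)\bigr)\dd\mu(y).
\]
The right hand side is at least the mean in the statement. As $L$ runs through a F\o lner sequence, the left hand side tends to $\int_S\kappa_y(\set{d(y)})\dd\mu$. Hence, for some $k$, on a subset of $S$ of positive measure $d(y)$ belongs to $Z(y)\coloneqq\set{\theta\mid\kappa_y(\set\theta)\ge1/k}$. Now apply Proposition~\ref{pr:split}.
\end{proof}

\section{The characteristic factor}\label{sec:char}

For $u,v,w\in L^\infty(X)$ and $f\in L^2(X)$, define
\[
\Lambda(u,v,w,f)\coloneqq\E_x\,u(x)\int v(y)\,w(xy)\,f(y+x)\dd\mu(y).
\]
Note that $\abs\Lambda\le\norm u_1\norm v_\infty\norm w_\infty\norm f_2$. Our aim is to find the part of $f$ that $\Lambda$ can see.

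\begin{defin}
For an $\Omega$-measurable $\alpha\colon X\to\hK$ and $Q\in\cQ$, let
\[
H(\alpha,Q)\coloneqq\set*{\phi\in L^2(X)\bigm|\phi(y+t)=Q(t)\,e\bigl(t(\alpha(y)+y\,\partial Q)\bigr)\phi(y)\text{ for all }t\in K}.
\]
Let $\Xi\coloneqq\cA\times\cQ$ and $o\coloneqq(0,1)\in\Xi$. For $\xi=(a,Q)\in\Xi$, let $P_\xi$ be the projection on $H_\xi\coloneqq H(a,Q)$. Let $\Pi$ be the projection on the closed span of all the $H_\xi$.
\end{defin}

For $Q=1$ these are eigenfunctions of a nonergodic system, with eigenvalue depending on the ergodic component, as in~\cite{FH}. Observe that $Q\in H(0,Q)$ and $H_o=L^2(\Omega)$.

\begin{lemma}\label{lem:basic}
The following properties hold.
\begin{enumerate}
\item\label{b1} The projection on the closed span of all the $H(\alpha,Q)$ is a conditional expectation, and so is $\Pi$.
\item\label{b2} Let $\phi\in H(\alpha,Q)$ and $\phi'\in H(\alpha',Q')$. Suppose that, for almost every $y$ with $\phi(y)\phi'(y)\ne0$, the functions $t\mapsto Q(t)e(t\alpha(y))$ and $t\mapsto Q'(t)e(t\alpha'(y))$ differ. Then $\phi\perp\phi'$. In particular the $H_\xi$ are pairwise orthogonal.
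\item\label{b3} If $\xi\ne o$, then $H_\xi\perp L^2(\cK)$.
\item\label{b4} If $(a,Q)\in\Xi\setminus\set o$, then $E(e(a)Q\mid\cK)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
\ref{b1}. If $\phi\in H(\alpha,Q)$, then $\abs\phi$ is $\Omega$-measurable, so bounded functions are dense in $H(\alpha,Q)$. In both cases these bounded functions span a unital algebra closed under conjugation.

\ref{b2}. We have $(\phi\overline{\phi'})(y+t)=R_y(t)(\phi\overline{\phi'})(y)$, where $R_y\in\cQ$ and $\partial R_y=\partial Q-\partial Q'$. The assumption gives $R_y\ne1$ wherever $\phi\phi'\neq0$. Integrate, average over $t$ in a F\o lner sequence, and use Fact~\ref{fact:quad}. For the last claim use Remark~\ref{rem:atomless}.

\ref{b3}. A direct computation shows that $T_\lambda$ maps $H(a,Q)$ onto $H(\lambda^2a,Q(\lambda\,\cdot))$, and that $\partial(Q(\lambda\,\cdot))=\lambda^2\partial Q$. If $\xi\ne o$, this gives infinitely many distinct elements of $\Xi$. An eigenfunction of $(T_\lambda)$ has projections of equal norm on all the corresponding spaces, so these projections vanish.

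\ref{b4}. If $Q\ne1$, then $e(a)Q\in H(0,Q)$ and point~\ref{b3} applies. Otherwise $a\ne0$. For an eigenfunction $g$ of $(T_\lambda)$, the quantity $\abs{\int e(\lambda a)\overline g\dd\mu}=\abs{\ip{T_\lambda e(a),g}}$ does not depend on $\lambda\ne0$. Its mean square is $0$, by Fact~\ref{fact:wiener} and Remark~\ref{rem:atomless}.
\end{proof}

The main result of this section is the following.

\begin{thm}\label{thm:char}
For all $u,v,w,f\in L^\infty(X)$ we have $\Lambda(u,v,w,f)=\Lambda(u,v,w,\Pi f)$.
\end{thm}

In its proof we may assume that all functions are bounded by $1$. We may also assume that $u$ is a function on $K$: replace it by its conditional expectation on $\beta K$, and approximate this in $L^1$ by continuous functions. We use twice the fact that $w(xy)$ is unchanged by $(x,y)\mapsto(\rho x,y/\rho)$.

\begin{lemma}\label{lem:vdc}
If $w$ and $F_x$, for $x\in K$, are measurable functions on $X$ bounded by $1$, then
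\[
\abs*{\E_x\int w(xy)F_x(y)\dd\mu}^2\le\E_\rho\abs*{\E_x\int F_{\rho x}(y/\rho)\overline{F_x(y)}\dd\mu}.
\]
\end{lemma}
\begin{proof}
Work in the Hilbert space obtained from bounded families in $L^2(X)$ with the inner product $\E_x\ip{\Phi_x,\Psi_x}$. Let $\Phi^\lambda_x(y)\coloneqq F_{\lambda x}(y/\lambda)$ and $W_x(y)\coloneqq\overline{w(xy)}$. By invariance, $\ip{\Phi^\lambda,W}=\ip{\Phi^1,W}$ and $\ip{\Phi^{\rho\lambda},\Phi^\lambda}=\ip{\Phi^\rho,\Phi^1}$. Thus $\Phi\coloneqq\E_\lambda\Phi^\lambda$ satisfies $\abs{\ip{\Phi^1,W}}^2\le\norm\Phi^2=\E_\lambda\E_\rho\ip{\Phi^{\rho\lambda},\Phi^\lambda}=\E_\rho\ip{\Phi^\rho,\Phi^1}$.
\end{proof}

\begin{pr}\label{pr:weyl}
If a bounded $f$ is orthogonal to every $H(\alpha,Q)$, then $\Lambda(u,v,w,f)=0$.
\end{pr}
\begin{proof}
Write $\Delta_sf\coloneqq A_sf\cdot\overline f$, and let $P^+_\theta$ be the projection on the $\theta$-eigenspace of $(A_t)$. Put
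\[
N_\theta(s)\coloneqq\norm{P^+_{s\theta}\Delta_sf}^2\qquad(\theta\in\hK,\ s\in K^\times).
\]
For each $s$ we have $\sum_\theta N_\theta(s)\le1$. We first claim that
\begin{equation}\label{eq:Nzero}
\E_s\,N_\theta(s)=0\qquad\text{for every }\theta\in\hK .
\end{equation}
Choose $Q$ with $\partial Q=\theta$ and let $g\coloneqq f\overline Q$. Then $\Delta_sg=\overline{Q(s)}e(-sy\theta)\Delta_sf$. As $y\mapsto e(sy\theta)$ is a unimodular $s\theta$-eigenfunction, $N_\theta(s)=\norm{E(\Delta_sg\mid\Omega)}^2$. For almost every $y$, the function $s\mapsto E(\Delta_sg\mid\Omega)(y)$ is positive definite, hence the Fourier transform of a measure $\sigma_y$ on $\hK$. By the mean ergodic theorem,
\[
\E_s\,N_\theta(s)=\int\sum_{c\in\hK}\sigma_y(\set c)^2\dd\mu(y).
\]
Suppose this is positive. Choose an $\Omega$-measurable $\alpha$ maximising $\sigma_y(\set{\alpha(y)})$. The operators $e(-s\alpha)A_s$ form a unitary representation. The projection $\phi$ of $g$ on its invariant vectors satisfies $\ip{g,\phi}=\int\sigma_y(\set{\alpha(y)})\dd\mu>0$. But $\phi Q\in H(\alpha,Q)$ and $\ip{f,\phi Q}=\ip{g,\phi}$, against the assumption. This proves~\eqref{eq:Nzero}.

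By Lemma~\ref{lem:vdc}, $\abs\Lambda^2\le\E_\rho\abs{I_\rho}$, where
\[
I_\rho=\E_x\,u_\rho(x)\int v_\rho(y)\,f(y/\rho+\rho x)\,\overline{f(y+x)}\dd\mu
\]
and $u_\rho,v_\rho$ are bounded by $1$. Fix a finite nonempty $L\subseteq K$. Replace $x$ by $x+t$, average over $t\in L$, and apply Cauchy--Schwarz to remove $v_\rho$. After translating $x$, and then substituting $y-x$ for $y$, we get
\[
\abs{I_\rho}^2\le\frac1{\abs L^2}\sum_{t,t'\in L}J_\rho(t-t'),\qquad J_\rho(s)\coloneqq\E_x\abs*{\ip*{A_{(\rho^2-1)x}T_{1/\rho}\Delta_{\rho s}f,\ \Delta_sf}} .
\]
Let $s\ne0$ and $\rho^2\ne1$. Since $P^+_{s\theta}T_{1/\rho}=T_{1/\rho}P^+_{\rho s\theta}$, Fact~\ref{fact:wiener} gives
\[
J_\rho(s)^2\le\sum_{\theta\in\hK}N_\theta(\rho s)N_\theta(s).
\]
For fixed $s$ this series converges uniformly in $\rho$, and each of its terms has mean $0$ in $\rho$ by~\eqref{eq:Nzero}. Hence $\E_\rho J_\rho(s)=0$, and so $\E_\rho\abs{I_\rho}^2\le1/\abs L$. As $L$ is arbitrary, $\Lambda=0$.
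\end{proof}

It remains to determine which frequencies $\alpha$ contribute. The next argument is a measurable version of Sah's lemma, the trick of killing cohomology with a central element.

\begin{pr}\label{pr:homog}
Let $\phi\in H(\alpha,Q)$ be bounded and vanish outside $S$. If $\Lambda(u,v,w,\phi)\ne0$, there are $a\in\cA$ and $c\in\hK$ such that $\alpha=a+c$ on a subset of $S$ of positive measure.
\end{pr}
\begin{proof}
Put $\epsilon_\rho(y)\coloneqq\alpha(\rho y)-\rho\alpha(y)$. We have
\[
\Lambda(u,v,w,\phi)=\E_x\,(uQ)(x)\int(v\phi)(y)\,w'(xy)\,e(x\alpha(y))\dd\mu,\qquad w'(y)\coloneqq w(y)e(y\,\partial Q).
\]
Apply Lemma~\ref{lem:vdc} and substitute $\rho y$ for $y$. This gives $\E_\rho\E_x\abs{\int v_\rho\,e(-x\epsilon_\rho)\dd\mu}>0$ for some functions $v_\rho$ with $\abs{v_\rho}\le\one_S$. By Fact~\ref{fact:wiener}, there are constants $c_\rho\in\hK$ such that the sets $S_\rho\coloneqq S\cap\set{\epsilon_\rho=c_\rho}$ satisfy
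\[
\delta\coloneqq\E_\rho\,\mu(S_\rho)>0 .
\]
Let $M$ be the $K$-linear span of the $c_\rho$, a countable set. We claim that, for some $r\ne1$,
\begin{equation}\label{eq:linked}
\E_\rho\,\mu\bigl(\set{y\mid y\in S_\rho,\ ry\in S_\rho,\ \epsilon_r(y)\in M}\bigr)>0 .
\end{equation}

For $y\in X$ define an equivalence relation on $K^\times$ by
\[
r\approx_yr'\iff\alpha(ry)/r-\alpha(r'y)/r'\in M .
\]
Then $\epsilon_\rho(ry)\in M$ if and only if $\rho r\approx_yr$. Let $\ell\coloneqq\E_\rho\one_{\set{\epsilon_\rho\in M}}\in L^2(X)$. By invariance of the mean, $T_r\ell=\E_\rho\one_{\set{y\mid\rho\approx_yr}}$. Therefore $\ell(r_1y)+\dots+\ell(r_ky)\le1$ for almost every $y$ at which $r_1,\ldots,r_k$ are pairwise inequivalent.

Let $S'_\rho\coloneqq S_\rho\cap\set{\ell>\delta/2}$. We have $\E_\rho\,\mu(S_\rho\setminus S'_\rho)\le\int_{\set{\ell\le\delta/2}}\ell\dd\mu\le\delta/2$, so $\E_\rho\,\mu(S'_\rho)\ge\delta/2$. Fix distinct $r_1,\ldots,r_n\in K^\times$ with $n>4/\delta^2$. The number of $i$ with $r_iy\in S'_\rho$ has mean greater than $2/\delta$, so it is at least $2/\delta$ on a set of pairs $(\rho,y)$ of positive mean. For such a pair, two of these $r_i$ are $\approx_y$-equivalent. By pigeonhole we may fix their indices $i\ne j$. Substituting $y$ for $r_iy$ gives~\eqref{eq:linked} with $r=r_j/r_i$.

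Now let $d(y)\coloneqq\alpha(ry)-\alpha(y)$. If $y$ and $ry$ both lie in $S_\rho$, the constant $c_\rho$ cancels and $d(\rho y)=\rho d(y)$. By~\eqref{eq:linked} and Lemma~\ref{lem:recurrent}, $d$ agrees with some $a'\in\cA$ on a subset of $S\cap\set{\epsilon_r\in M}$ of positive measure. As $M$ is countable, $\epsilon_r$ is equal to a constant $c'$ on a further subset of positive measure. There $a'=d=(r-1)\alpha+c'$, that is, $\alpha=(a'-c')/(r-1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
By Lemma~\ref{lem:basic}(\ref{b1}), the component of $f$ orthogonal to all the $H(\alpha,Q)$ is bounded. It is annihilated by $\Pi$, and it does not contribute to $\Lambda$ by Proposition~\ref{pr:weyl}. By continuity it is therefore enough to treat a bounded $f\in H(\alpha,Q)$.

By exhaustion, partition $X$ into $\Omega$-measurable sets $S_0,S_1,\ldots$ as follows. For $i\ge1$ we have $\alpha=a_i+c_i$ on $S_i$, with $a_i\in\cA$ and $c_i\in\hK$, while $S_0$ meets every set $\set{\alpha=a+c}$ in a null set. For $i\ge1$, the function $f\one_{S_i}$ lies in $H(a_i,Q\,e(\cdot\,c_i))$, so it is fixed by $\Pi$. The function $f\one_{S_0}$ is annihilated by $\Pi$, by Lemma~\ref{lem:basic}(\ref{b2}), and it does not contribute to $\Lambda$, by Proposition~\ref{pr:homog}.
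\end{proof}

\section{Choosing a colour}\label{sec:pos}

Fix a colouring of $K$ with $r$ colours, which we also regard as a partition of $X$. This section is devoted to the following statement.

\begin{thm}\label{thm:pos}
There are a colour $C$ and a set $U_0\subseteq C$ of positive measure such that $\Lambda(\one_U,\one_C,\one_U,\one_C)>0$ for every $U\subseteq U_0$ of positive measure.
\end{thm}

\begin{rem}\label{rem:indep}
Consider finitely many functions of the form $e(a)Q$, with $(a,Q)\in\Xi$. Every product of their integer powers has the same form. By Lemma~\ref{lem:basic}(\ref{b4}), it is either $1$ or orthogonal to $L^2(\cK)$. So these functions are jointly independent of $\cK$, and their joint law is the Haar measure of a closed subgroup of a torus. In particular, they are all close to $1$ with positive probability. The same argument applies to finitely many characters $\chi$, with $\cI$ in place of $\cK$.
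\end{rem}

\begin{defin}
A \emph{window} is a set of the form
\[
B=D\cap\set{y\mid\abs{\chi(y)-1}<\epsilon\text{ for all }\chi\in F},
\]
where $D\in\cI$ has positive measure, $F$ is a finite set of characters of $K^\times$, and $\epsilon>0$. For a window $B$ and a colour $C$, we put
\[
m_B\coloneqq E(\one_B\mid\Omega),\qquad p_{B,C}(\xi)\coloneqq\frac{\norm{P_\xi\one_{B\cap C}}^2}{\norm{m_B}^2}\quad(\xi\in\Xi),
\]
and we write $p_{B,C}(J)\coloneqq\sum_{\xi\in J}p_{B,C}(\xi)$ for $J\subseteq\Xi$.
\end{defin}

Windows belong to $\cK$, and they have positive measure by Remark~\ref{rem:indep}. The function $m_B$ is $\cK$-measurable too, because $E(\,\cdot\mid\Omega)$ commutes with dilations and so preserves their eigenspaces. The next bound does not deteriorate as $B$ shrinks, and the rest of the argument depends on this.

\begin{lemma}\label{lem:bessel}
For every window $B$ and colour $C$ we have $\sum_\xi\abs{P_\xi\one_{B\cap C}}^2\le m_B^2$ almost everywhere. In particular $p_{B,C}(\Xi)\le1$.
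\end{lemma}
\begin{proof}
Let $f\coloneqq\one_{B\cap C}$. By points~\ref{b1} and~\ref{b3} of Lemma~\ref{lem:basic}, $0\le\Pi f\le\Pi\one_B=m_B$. Each $H_\xi$ is stable under multiplication by $\one_S$ for $S\in\Omega$, so
\[
\int_S\sum_\xi\abs{P_\xi f}^2\dd\mu=\int_S\abs{\Pi f}^2\dd\mu\le\int_Sm_B^2\dd\mu .
\]
The first and the last integrand are $\Omega$-measurable, and the conclusion follows.
\end{proof}

For finite $J\subseteq\Xi$, let $N_J$ be the set of those $y\in X$ such that, for all $(a,Q)\in J$, both $Q(y)$ and $e(a(y)+y\,\partial Q)$ have argument in $(-\pi/4,\pi/4)$. By Remark~\ref{rem:indep}, $N_J$ has positive measure and is independent of $\cK$.

\begin{lemma}\label{lem:choice}
There are a colour $C$, a number $\delta\in(0,1]$, a finite set $J\subseteq\Xi$ containing $o$, and a window $B_0$ such that:
\begin{enumerate}
\item\label{c1} $\mu(C\cap N_J\cap B_0)>0$;
\item\label{c2} for every window $B\subseteq B_0$ and every finite $J'\subseteq\Xi$ there is a window $B'\subseteq B$ with $p_{B',C}(o)\ge\delta$ and $p_{B',C}(J'\setminus J)\le\delta/4$.
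\end{enumerate}
\end{lemma}
\begin{proof}
Call a window \emph{$(C,\delta)$-rich} if each of its subwindows contains a window $B'$ with $p_{B',C}(o)\ge\delta$. This property passes to subwindows. Treating one colour at a time, we find a window $B_1$, a number $\delta\in(0,1]$ and a set $\mathcal C$ of colours with the following properties. If $C\in\mathcal C$, then $B_1$ is $(C,\delta)$-rich. If $C\notin\mathcal C$, no subwindow of $B_1$ is $(C,\delta')$-rich for any $\delta'>0$.

Fix $C\in\mathcal C$. Suppose that point~\ref{c2} fails for a pair $(B,J)$ with $B\subseteq B_1$, in place of $(B_0,J)$. Then there are a window $B'\subseteq B$ and a finite $J'\supseteq J$ such that every window $B''\subseteq B'$ with $p_{B'',C}(o)\ge\delta$ has $p_{B'',C}(J'\setminus J)>\delta/4$. Replace $(B,J)$ by $(B',J')$ and repeat. This cannot go on for more than $4/\delta$ steps, since otherwise richness would give a window with $p_{B'',C}(\Xi)>1$. So we reach a pair satisfying point~\ref{c2}. That property is preserved when the window shrinks and $J$ grows. Starting from $(B_1,\set o)$, we may thus find one pair $(B_0,J)$ satisfying point~\ref{c2} for all $C\in\mathcal C$.

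Let $\nu\coloneqq\mu(N_J)$. For $C\notin\mathcal C$, every subwindow of $B_0$ contains a window all of whose subwindows $B$ have $p_{B,C}(o)<(\nu/r)^2$. Hence there is a window $B\subseteq B_0$ satisfying this inequality for all $C\notin\mathcal C$. Since $N_J$ is independent of $\cK$,
\[
\int_{N_J\cap B}m_B\dd\mu=\nu\int_Bm_B\dd\mu=\nu\norm{m_B}^2 .
\]
So some colour $C$ has $\int_{C\cap N_J\cap B}m_B\dd\mu\ge(\nu/r)\norm{m_B}^2$, and this colour satisfies point~\ref{c1}. Moreover $\ip{P_o\one_{B\cap C},m_B}=\ip{\one_{B\cap C},m_B}\ge(\nu/r)\norm{m_B}^2$, whence $p_{B,C}(o)\ge(\nu/r)^2$. Therefore $C\in\mathcal C$, and point~\ref{c2} holds as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pos}]
Take $C,\delta,J,B_0$ from Lemma~\ref{lem:choice} and set $U_0\coloneqq C\cap N_J\cap B_0$. Let $D_0\in\cI$ be the invariant set in the definition of $B_0$. Fix $U\subseteq U_0$ of positive measure, and put $\eta\coloneqq\delta\mu(U)^2/8$.

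\paragraph{The coefficients.} For $\xi=(a,Q)\in\Xi$ define
\[
c_\xi\coloneqq\E_x\,\one_U(x)Q(x)\,T_x\bigl(\one_U\,e(a+y\,\partial Q)\bigr).
\]
As $a$ is homogeneous, each $\phi\in H_\xi$ satisfies $A_x\phi=Q(x)\,T_x(e(a+y\,\partial Q))\,\phi$. By Theorem~\ref{thm:char}, for bounded $f$ we get
\begin{equation}\label{eq:expand}
\Lambda(\one_U,f,\one_U,f)=\sum_{\xi\in\Xi}\int f\cdot P_\xi f\cdot c_\xi\dd\mu .
\end{equation}
From the definition of $c_\xi$ and the inclusion $U\subseteq N_J$ we have, almost everywhere,
\begin{equation}\label{eq:signs}
\abs{c_\xi}\le c_o\quad(\xi\in\Xi),\qquad\Re c_\xi\ge0\quad(\xi\in J).
\end{equation}

\paragraph{A window on which they are almost constant.} By~\eqref{eq:kron},
\[
c_{(a,Q)}(y)=\sum_\chi\widehat u(Q,\chi)\,\widehat w_y(a,\partial Q,\chi)\,\chi(y),
\]
where, for $\theta\in\hK$,
\[
\widehat u(Q,\chi)\coloneqq\int_UQ\chi\dd\mu,\qquad\widehat w_y(a,\theta,\chi)\coloneqq E\bigl(\one_U\,e(a+y\theta)\overline\chi\bigm|\cI\bigr)(y).
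\]
By Lemma~\ref{lem:basic}(\ref{b4}), the functions $Q\chi$ are orthonormal, and the functions $e(a+y\theta)\overline\chi$ are orthonormal conditionally on $\cI$. By Bessel's inequality, $\norm{\widehat u}_{\ell^2}\le1$, only countably many coordinates of $\widehat w$ are nonzero, and $\norm{\widehat w_y}_{\ell^2}\le1$ almost everywhere. By Cauchy--Schwarz in $\chi$, the formula above expresses $c(y)\coloneqq(c_\xi(y))_\xi\in\ell^2(\Xi)$ as a bilinear function of $(\widehat u,\widehat w_y)$ of norm at most $1$.

Let $c^*(y)\in\ell^2(\Xi)$ be given by the same formula with every $\chi(y)$ replaced by $1$. This function is $\cI$-measurable. It vanishes outside $D_0$, because $U\subseteq D_0$. Moreover,
\[
\int c^*_o\dd\mu=\sum_\chi\abs*{\int_U\chi\dd\mu}^2\ge\mu(U)^2 .
\]
Hence $\Re c^*_o\ge\mu(U)^2$ on some $D\in\cI$ of positive measure contained in $D_0$.

Approximate $\widehat u$ by a finitely supported vector. Shrinking $D$, approximate $\widehat w_y$, uniformly on $D$, by a finitely supported vector that does not depend on $y$. Only finitely many $\chi$ occur in these approximations, and we may require them all to be close to $1$. We obtain a window $B\subseteq B_0\cap D$ and a finitely supported $z\in\ell^2(\Xi)$ such that
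\[
\norm{c(y)-z}_{\ell^2}\le\eta\quad\text{and}\quad\norm{c^*(y)-z}_{\ell^2}\le\eta\qquad\text{for almost every }y\in B .
\]
Let $\kappa\coloneqq\Re z_o$. Then $\kappa\ge\mu(U)^2-\eta>0$, and~\eqref{eq:signs} gives
\begin{equation}\label{eq:zsigns}
\abs{z_\xi}\le\kappa+2\eta\quad(\xi\in\Xi),\qquad\Re z_\xi\ge-\eta\quad(\xi\in J).
\end{equation}

\paragraph{The lower bound.} Let $J'$ be the support of $z$, and take $B'\subseteq B$ from Lemma~\ref{lem:choice}(\ref{c2}). Write $f\coloneqq\one_{B'\cap C}$ and $p\coloneqq p_{B',C}$. By Lemma~\ref{lem:bessel} and Cauchy--Schwarz in $\xi$, replacing each $c_\xi$ by $z_\xi$ in~\eqref{eq:expand} changes its value by at most
\[
\eta\int_{B'}m_{B'}\dd\mu=\eta\norm{m_{B'}}^2 .
\]
As $f$ is real, $\int f\cdot P_\xi f\dd\mu=\norm{P_\xi f}^2$. We split the resulting sum according to whether $\xi=o$, $\xi\in J\setminus\set o$ or $\xi\in J'\setminus J$, and use~\eqref{eq:zsigns}:
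\begin{align*}
\frac{\Lambda(\one_U,f,\one_U,f)}{\norm{m_{B'}}^2}&\ge\sum_\xi p(\xi)\Re z_\xi-\eta\ge\delta\kappa-\eta-\frac\delta4(\kappa+2\eta)-\eta\\
&\ge\frac{3\delta}4\bigl(\mu(U)^2-\eta\bigr)-3\eta>0 .
\end{align*}
Since $0\le f\le\one_C$, this proves the theorem.
\end{proof}

\section{Ramsey PR of sums and products}\label{sec:RPR}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Take $C$ and $U_0$ from Theorem~\ref{thm:pos}. For $V\subseteq K$, set $m(V)\coloneqq\mu(V\cap U_0)/\mu(U_0)$. Then $m(C)=1$, and $m$ is bounded by a multiple of the translation-invariant mean $V\mapsto\mu(V)$.

Suppose that $m(V)>0$. Let $U\coloneqq V\cap U_0$ and, for $x\in K^\times$, let
\[
I(x)\coloneqq\mu\bigl(\set{y\in C\mid xy\in U,\ y+x\in C}\bigr).
\]
By Theorem~\ref{thm:pos}, $\E_x\one_V(x)I(x)\ge\E_x\one_U(x)I(x)>0$. So $I(x)>0$ for some nonzero $x\in V$. The substitution $q=xy$ shows that
\[
I(x)=\mu(U_0)\cdot m\bigl(\set{q\in V\mid q/x\in C,\ x+q/x\in C}\bigr).\qedhere
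\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By passing to a subfield, we may assume that $K$ is countable. Take $C$ and $m$ from Theorem~\ref{thm:B}, and note that finite sets are $m$-null. Let $V_1\coloneqq C\setminus\set{0,1}$. Given $V_i$ with $m(V_i)>0$, use Theorem~\ref{thm:B} to choose $h_i\in V_i$ such that
\[
V_{i+1}\coloneqq\set{q\in V_i\setminus\set{h_i,h_i^2}\mid q/h_i\in C,\ h_i+q/h_i\in C}
\]
has positive mean. If $i<j$, then $h_j\in V_{i+1}$. Hence $h_j\ne h_i$, and $h_i$, $h_j/h_i$ and $h_i+h_j/h_i$ all lie in $C$. The removal of $h_i^2$ ensures in addition that $h_i\neq h_j/h_i$.

If $K=\Q$, first refine the colouring so that each colour is contained in one of $(-\infty,0)$, $[0,1]$ and $(1,\infty)$. Bounded sets are null for every translation-invariant mean, and $C$ contains a quotient of two of its elements. So $C\subseteq(1,\infty)$, and the sequence is positive and increasing.
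\end{proof}

We now translate this into the language of~\cite{RW}. Call an ultrafilter on $K^2$ a \emph{Ramsey's witness} if each of its members contains $\set{(h_i,h_j)\mid i<j}$ for some injective sequence $(h_i)$.

\begin{co}\label{co:RW}
Let $K$ be an infinite field.
\begin{enumerate}
\item The formula $(x\ne y)\wedge(x+y=z)\wedge(xy=t)$ is Ramsey PR over $K$ in $(x,t),y,z$.
\item The equation $x^2+y=xz$ is Ramsey PR over $K$ in $(x,y),z$.
\item Some Ramsey's witness on $K^\times\times K$ has the same image under the four maps sending $(x,t)$ to $x$, $t$, $t/x$ and $x+t/x$.
\end{enumerate}
\end{co}
\begin{proof}
The first two points are contained in Theorem~\ref{thm:A} and its proof. For the third we argue as in~\cite[Section~3]{RW}. Each finite colouring determines the set of pairs $(x,t)$ on which the four maps take values of one colour. These sets form a filter base. By Theorem~\ref{thm:A}, each of them contains all increasing pairs from an injective sequence. By Ramsey's Theorem, the sets without this property form an ideal, so the filter base extends to an ultrafilter avoiding that ideal.
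\end{proof}

The first point is the version over $K$ of the entry $(x,t),y,z$ of~\cite[Table~3]{RW}. It implies the versions of the two other unknown entries with Ramsey pair $(x,t)$, namely $(x,t)\mid y,z$ and $(x,t),z\mid y$.

\begin{rem}
Over $\Q$, the witness in Corollary~\ref{co:RW} cannot be a tensor square $u\otimes u$. Indeed, suppose that $u$ is nonprincipal and is the image of $u\otimes u$ under $(x,t)\mapsto t/x$. Then $u$ concentrates on the positive rationals, where $\psi(x)\coloneqq\log x\bmod1$ is an injective homomorphism. The limit $s$ of $\psi$ along $u$ satisfies $s-s=s$, so $s=0$. Say $\psi(x)\in(0,1/4)$ for $u$-most $x$; the other sign is symmetric. For each such $x$, $u$-most $t$ have $0<\psi(t)<\psi(x)$. So $\psi(t/x)\in(-1/4,0)$, a contradiction.
\end{rem}

\section{Open problems}\label{Section: open problems}\label{sec:open}

Our argument needs a mean that is invariant under both translations and dilations. There is no such mean on $\N$, and the original question from~\cite{RW} is left untouched.

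\begin{problem}
Does Theorem~\ref{thm:A} hold with $\N$ in place of $K$?
\end{problem}

In Theorem~\ref{thm:A} the first summand is always a term of the sequence. One may ask for a version in which both summands are quotients.

\begin{problem}
Does every finite colouring of $\Q$ admit an injective sequence $(h_i)$ such that all $h_j/h_i$ and all $h_j/h_i+h_k/h_j$, for $i<j<k$, have the same colour?
\end{problem}

The inductive step would then involve several translates $y+\lambda x$ at once, so quadratic phases would no longer be enough to control the averages.

Finally, $x$ can also be paired with $x+y$. We do not know the answer in this case, even over $\Q$.

\begin{problem}
Does every finite colouring of $\Q$ admit an injective sequence $(h_i)$ such that all $h_i$, $h_j-h_i$ and $h_i(h_j-h_i)$, for $i<j$, have the same colour?
\end{problem}

\end{document}
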